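\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\erh}{Erd\H{o}s--Hajnal}

\begin{document}
\title{Chains and monotone paths have the Erd\H{o}s--Hajnal property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graph $H$ has the \erh{} property if $H$-free graphs have cliques or stable sets of polynomial size. Nguyen, Scott and Seymour proved this when every prime induced subgraph of $H$ with at least three vertices has a vertex of degree one, and so does its complement. Recently it was also proved for all paths.

We extend both results. A \emph{chain} is a graph whose vertices can be listed so that, among the vertices that follow any given one, the first is its only neighbour or its only nonneighbour. We show that every chain has the \erh{} property, so chains may be allowed as prime induced subgraphs in the theorem of Nguyen, Scott and Seymour. We also show that every monotone path has the \erh{} property as an ordered graph; Pach and Tomon had proved the version in which its complement is excluded as well. The proofs run iterative sparsification once for each vertex of $H$.
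\end{abstract}
\maketitle

\section{Introduction}

Our graphs are finite, without loops or parallel edges. We write $|G|$ for the number of vertices of $G$, $\overline G$ for its complement, and $G[S]$ for the subgraph induced on $S$. If no induced subgraph of $G$ is isomorphic to $H$, we call $G$ \emph{$H$-free}. We are concerned with the following problem of Erd\H{o}s and Hajnal~\cite{eh}.

\begin{conjecture}\label{conj:eh}
For each graph $H$ there is $\tau>0$ such that all $H$-free graphs $G$ contain a clique or stable set with at least $|G|^\tau$ vertices.
\end{conjecture}

When this holds, $H$ has the \emph{\erh{} property}, with \emph{exponent} $\tau$. To \emph{substitute} $H_2$ for a vertex $v$ of $H_1$ is to replace $v$ by a copy of $H_2$, all of whose vertices inherit the neighbours of $v$. A graph is \emph{prime} if it does not arise in this way from two smaller graphs. By a theorem of Alon, Pach and Solymosi~\cite{aps}, only prime graphs need be considered:

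\begin{theorem}\label{thm:aps}
The class of graphs with the \erh{} property is closed under substitution.
\end{theorem}

The conjecture holds for the bull~\cite{bull} and the five-cycle~\cite{c5}. The first infinite family of prime examples is due to Nguyen, Scott and Seymour~\cite{nss4}. Call a vertex a \emph{leaf} if it has degree one, and a \emph{co-leaf} if it is a leaf of the complement.

\begin{theorem}\label{thm:nss}
If every prime induced subgraph of $H$ with at least three vertices has a leaf and a co-leaf, then $H$ has the \erh{} property.
\end{theorem}

The same authors then settled the five-vertex path~\cite{nss7}. Huang, Ju and Zhou~\cite{hjz} added two six-vertex graphs, and Tran and Nguyen~\cite{tn} a third. In October 2026 the conjecture was proved for all paths, independently by Huang, Zhou and Zhou~\cite{hzz} and by Nguyen~\cite{ng}. (Nguyen also reports a proof by a team at Google Research and DeepMind, who obtained further special cases that we have not seen.) In addition, Nguyen treats two families $S_{1,2,t}$ and $S'_{1,2,t}$, which include the graphs of~\cite{hjz}. The first consists of three paths $r\hbox{-}q$, $r\hbox{-}p_1\hbox{-}p_2$ and $r\hbox{-}z_1\hbox{-}\cdots\hbox{-}z_t$, and the second has the extra edge $p_1q$.

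Paths and these two families are instances of one construction. A graph $H$ is a \emph{chain} if its vertices can be listed as $v_1,\ldots,v_h$ so that, for each $i<h$, either
\begin{itemize}
\item $v_i$ is adjacent to $v_{i+1}$, and to none of $v_{i+2},\ldots,v_h$; or
\item $v_i$ is nonadjacent to $v_{i+1}$, and adjacent to all of $v_{i+2},\ldots,v_h$.
\end{itemize}
The term comes from Chudnovsky, Kim, Oum and Seymour~\cite{ckos}, who list the vertices in the opposite order; chains are one of their families of unavoidable induced subgraphs of large prime graphs. Our first result is:

\begin{theorem}\label{thm:chain}
Every chain has the \erh{} property.
\end{theorem}

Every binary word gives a chain. The constant words give the paths and their complements, and the list $z_t,\ldots,z_1,r,p_2,p_1,q$ shows that $S_{1,2,t}$ and $S'_{1,2,t}$ are chains. For a new example, take the complement of a path with at least five vertices, and attach a pendant path with at least two edges at one of its ends. This chain is prime and has no co-leaf, and to our knowledge it is not covered by earlier results. Theorem~\ref{thm:chain} yields the following strengthening of Theorem~\ref{thm:nss}.

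\begin{theorem}\label{thm:class}
If every prime induced subgraph of $H$ with at least three vertices either is a chain, or has a leaf and a co-leaf, then $H$ has the \erh{} property.
\end{theorem}

Our second result is about \emph{ordered graphs}, that is, graphs with a linear order on the vertex set; isomorphisms must now respect the order. The \emph{monotone path} $M_h$ is the $h$-vertex path with its natural order. Pach and Tomon~\cite{pt} found cliques or stable sets of polynomial size in ordered graphs that are both $M_h$-free and $\overline{M_h}$-free, and this was extended to many other pairs in~\cite{nss4}. We show that one exclusion suffices.

\begin{theorem}\label{thm:mono}
Every monotone path has the \erh{} property as an ordered graph.
\end{theorem}

This also implies the theorem for unordered paths. Already $M_4$ is among the ordered graphs left open in~\cite{nss4}.

The statement one would most like is Theorem~\ref{thm:nss} with the words ``and a co-leaf'' deleted, which would include all forests. We have not been able to prove that; see Section~\ref{sec:cor}.

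A set $S\subseteq V(G)$ is \emph{$\eps$-restricted} if $G[S]$ or its complement has maximum degree at most $\eps|S|$. We need R\"odl's theorem~\cite{rodl}:

\begin{theorem}\label{thm:rodl}
Given $H$ and $\eps\in(0,\frac12)$, there is $\delta>0$ such that each $H$-free graph $G$ has an $\eps$-restricted set of size at least $\delta|G|$.
\end{theorem}

For chains and monotone paths we will show that $\delta$ can be taken polynomial in $\eps$.

The proof uses the iterative sparsification method of~\cite{nss4}, a variant of the comb lemma of~\cite{c5}, and an argument about vertices that are mixed on many blocks, which follows~\cite{nss6,nss7,hjz}. The closest earlier work is~\cite{hzz,ng}. In particular, Nguyen~\cite{ng} also builds a path with the help of auxiliary ``bookkeeping'' blockades. Those two proofs first find long blockades whose pairs are nearly complete or nearly anticomplete, and then deal with the errors by a second argument designed for paths. We instead repeat the whole sparsification once for each vertex of $H$, and turn the errors of one round into the input of the next. This treats edges and nonedges alike, which is why it works for all chains.

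\section{Blind blockades, and a sketch of the proof}\label{sec:sketch}

A vertex is \emph{complete} to a set if it is adjacent to all its members, and \emph{anticomplete} if it is adjacent to none. A vertex $z\notin B$ is \emph{$x$-mixed} on $B$ if it has at least $x|B|$ neighbours and at least $x|B|$ nonneighbours in $B$. The \emph{density} between disjoint nonempty sets $A,B$ is the number of edges between them divided by $|A||B|$.

A \emph{blockade} is a sequence of pairwise disjoint nonempty sets of vertices, its \emph{blocks}. Its \emph{length} is the number of blocks, and its \emph{width} is the size of a smallest block. A blockade is
\begin{itemize}
\item \emph{$x$-homogeneous} if the densities between its blocks are all at most $x$, or all at least $1-x$;
\item \emph{$x$-pure} if each of these densities is at most $x$ or at least $1-x$; and
\item \emph{split by} a set $W$, disjoint from the blocks, if for every ordered pair $(C,C')$ of distinct blocks, some vertex of $W$ is complete to $C$ and anticomplete to $C'$.
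\end{itemize}

From here to the end of Section~\ref{sec:iter}, $H$ is a chain $v_1,\ldots,v_h$ with $h\ge3$, and $c:=(10h)^{-2}$. Let $H_i:=H[\{v_i,\ldots,v_h\}]$. A vertex $z\notin A$ is \emph{$i$-blind} on $A$ if there is no isomorphism from $H_i$ to an induced subgraph of $G$ that sends $v_i$ to $z$ and all other vertices into $A$. A blockade is \emph{$i$-blind} if each vertex of each block is $i$-blind on every other block. This property survives shrinking the blocks. In an $H$-free graph all blockades are $1$-blind, and no blockade of length at least two is $h$-blind. The definition of a chain enters through the next observation.

\begin{lemma}\label{lem:descent}
Let $i<h$, and let every vertex of $W$ be $i$-blind on $A$. Then every blockade in $A$ that is split by $W$ is $(i+1)$-blind.
\end{lemma}
\begin{proof}
Suppose that $C,C'$ are distinct blocks, and some copy of $H_{i+1}$ has $v_{i+1}$ in $C$ and its other vertices in $C'$. If $v_iv_{i+1}$ is an edge, choose $z\in W$ complete to $C$ and anticomplete to $C'$. Otherwise choose $z\in W$ complete to $C'$ and anticomplete to $C$. Adding $z$ to the copy shows that $z$ is not $i$-blind on $A$, a contradiction. This proves Lemma~\ref{lem:descent}.
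\end{proof}

Say that $H$ is \emph{$i$-divisive} if there is $d\ge1$ with the following property: for all $x\in(0,c]$, every $H$-free graph $G$ with $|G|\ge x^{-d}$ has a blockade of some length $k\ge2$ and width at least $\max(x,1/k)^d|G|$ that is $x$-homogeneous or $i$-blind. Clearly $d$ may be increased. Dividing $V(G)$ into two nearly equal parts shows that $H$ is $1$-divisive. We will prove that $i$-divisive implies $(i+1)$-divisive. When $i=h$, only the homogeneous outcome is left, and the theorem follows.

Here is how a round goes. Suppose that we have reached a large $y$-restricted set, where $y$ may be much larger than $x$, and that we cannot pass to a large $y^2$-restricted subset. By nesting the blockades from the previous round, we find an $i$-blind blockade whose length is a large power of $1/y$ (Section~\ref{sec:long}). We try to make it $x^3$-pure while shrinking its blocks only by a power of $y$. If this fails, then one block contains a long blockade that is split by the others, and so is $(i+1)$-blind (Section~\ref{sec:chain}). That blockade may be far too thin to help at the scale $y$. But it is then correspondingly long, so we can accept it as an outcome of the round. If instead we obtain a pure blockade, then the \erh{} property of $H_2$ shows that few vertices are $x$-mixed on a typical block (Section~\ref{sec:pure}). Since we are in a restricted set, this leads to an $x$-homogeneous blockade (Section~\ref{sec:iter}).

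\section{Lengthening a blockade}\label{sec:long}

\begin{lemma}\label{lem:restr}
Let $\eps\in(0,\frac12]$ and $w>0$. If $G$ has an $(\eps/8)$-homogeneous blockade of length $k\ge8/\eps$ and width at least $w$, then $G$ has an $\eps$-restricted set of size at least $w$.
\end{lemma}
\begin{proof}
By complementing, assume that the densities are at most $\eps/8$. Choose $m:=\lceil w\rceil$ vertices at random from each block, and let $S$ be their union. The expected sum of the degrees of $G[S]$ is at most $km^2+\eps k^2m^2/8\le\eps|S|^2/4$; fix a choice achieving this bound. At least half of the vertices of $S$ have degree at most $\eps|S|/2$ in $G[S]$, and they form the required set. This proves Lemma~\ref{lem:restr}.
\end{proof}

The next lemma is a version of~\cite[Section 4]{nss4} with three kinds of blockade in place of two.

\begin{lemma}\label{lem:long}
If $H$ is $i$-divisive, there is $D\ge1$ such that for all $\eps\in(0,\frac12]$, every $H$-free graph $G$ has either
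\begin{itemize}
\item an $\eps$-restricted set of size at least $\eps^D|G|$; or
\item an $i$-blind blockade of length at least $1/\eps$ and width at least $\eps^D|G|$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $d\ge h$ as in the definition of $i$-divisive. Put $D:=52d^2$, $\eta:=\eps/8$, $x:=\eta^{8d+1}$ and $w:=\eta^{4d}|G|$. Then $x\le c$, and $x^dw\ge\eps^D|G|$ since $\eta\ge\eps^4$. Suppose that both outcomes fail. Sets of size at most one are $\eps$-restricted, so $\eps^D|G|>1$, and hence $w>x^{-d}$.

For $S\subseteq V(G)$ with $|S|\ge w$, consider the blockades in $S$ of width at least $w$. Let $\alpha(S)$ be the greatest length of one with at most $x|G|^2$ edges between each two blocks. Define $\beta(S)$ in the same way with nonedges, and let $\gamma(S)$ be the greatest length of an $i$-blind one. All three numbers are at least one.

\begin{claim}\label{cl:long}
$\alpha(S)\beta(S)\gamma(S)\ge\eta(|S|/w)^{1/d}$ whenever $|S|\ge w$.
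\end{claim}

We use induction on $|S|$, and may assume that $|S|>\eta^{-d}w$. There is an $x$-homogeneous or $i$-blind blockade $(B_1,\ldots,B_k)$ in $S$, with $k\ge2$ and width at least $\max(x,1/k)^d|S|$. If $k\ge1/\eta$, then since its width is at least $x^dw$, it gives one of the outcomes (using Lemma~\ref{lem:restr} in the homogeneous case). So $k<1/\eta$, and each $|B_j|\ge|S|/k^d>w$. According to the kind of blockade, one of $\alpha,\beta,\gamma$ has value on $S$ at least the sum of its values on $B_1,\ldots,B_k$. The other two are monotone under inclusion. Thus
\[\alpha(S)\beta(S)\gamma(S)\ge\sum_{j=1}^k\alpha(B_j)\beta(B_j)\gamma(B_j)\ge k\eta\Bigl(\frac{|S|}{k^dw}\Bigr)^{1/d},\]
which proves Claim~\ref{cl:long}.

For $S=V(G)$ the product is at least $\eta^{-3}$, so one factor is at least $1/\eta$. If it is $\gamma$, the second outcome holds. Otherwise, since $x|G|^2=\eta w^2$, we have an $\eta$-homogeneous blockade, and Lemma~\ref{lem:restr} gives the first outcome. This proves Lemma~\ref{lem:long}.
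\end{proof}

\section{Using the chain}\label{sec:chain}

The first three lemmas of this section do not involve $H$. We begin with a form of the comb lemma of Chudnovsky, Scott, Seymour and Spirkl~\cite{c5}.

\begin{lemma}\label{lem:comb}
Let $X$ be a finite set, let $s>0$, and let $\mathcal S$ be a family of subsets of $X$, each of size at most $|X|/2$. Then either
\begin{itemize}
\item some $Y\subseteq X$ with $|Y|\ge|X|/4$ meets each member of $\mathcal S$ in fewer than $s$ elements; or
\item for some $k\ge2$ there are $k$ members of $\mathcal S$, each containing at least $\max(s/2,|X|/k^{14})$ elements that lie in none of the other $k-1$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $S_1,\ldots,S_n\in\mathcal S$ greedily, each time making $P_j:=S_j\setminus(S_1\cup\cdots\cup S_{j-1})$ as large as possible, for as long as $p_j:=|P_j|$ can be made at least $s$. Then $p_1\ge\cdots\ge p_n\ge s$. If $\sum p_j\le3|X|/4$, the uncovered elements satisfy the first outcome. So assume that $\sum_{j\ge2}p_j>|X|/4$, and choose $m\in\{2,\ldots,n\}$ with $m^{3/2}p_m$ maximum. Since $\sum_{j\ge2}j^{-3/2}<2$, we have $p_m>|X|/(8m^{3/2})$.

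If $m\le48$, then $|S_1\setminus S_2|\ge|S_2\setminus S_1|=p_2\ge\max(s,|X|/2^{14})$, and we take $k=2$. Otherwise let $J:=\{j:m/2<j\le m\}$. For $j\in J$ we have $p_m\le p_j<3p_m$. By the greedy choice at step $\min J$, each member of $\mathcal S$ contains at most $3p_m$ elements of $\bigcup_{j\in J}P_j$.

Form $R\subseteq J$ by including each index independently with probability $1/12$. The sum of $|S_{j'}\cap P_j|$ over ordered pairs of distinct $j,j'\in R$ has expectation at most $p_m|J|/48$. Call $j\in R$ \emph{bad} if the sets $S_{j'}$ with $j'\in R\setminus\{j\}$ cover more than $p_m/2$ elements of $P_j$. The expected number of bad indices is at most $|J|/24$. Hence for some $R$, the number $k$ of its indices that are not bad is at least $|J|/24\ge m/48>1$. These give the second outcome, because $p_m/2\ge s/2$ and $p_m/2>|X|/(16(48k)^{3/2})\ge|X|/k^{14}$. This proves Lemma~\ref{lem:comb}.
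\end{proof}

\begin{lemma}\label{lem:split}
Let $\eps\in(0,\frac12]$ and $x\in(0,1)$. Let $A,W$ be disjoint nonempty sets of vertices of a graph, and give the vertices of $W$ nonnegative weights with sum one. Then either
\begin{itemize}
\item there is $X\subseteq A$ with $|X|\ge\eps^{42}|A|$ such that the vertices of $W$ that are $x$-mixed on $X$ have total weight at most $\eps$; or
\item there is a blockade in $A$, split by $W$, of length $k\ge1/\eps$ and width at least $\max(x\eps^{42}/2,k^{-56})|A|$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that neither holds. Put $w:=\eps^{42}|A|$ and $s:=xw$. For $X\subseteq A$ with $|X|\ge w$, let $m(X)$ be the weight of the set of vertices in $W$ that have at least $s$ neighbours and at least $s$ nonneighbours in $X$. Then $m(X)>\eps$, because the first outcome fails. Let $\gamma(X)\ge1$ be the greatest length of a blockade in $X$ of width at least $w$ that is split by $W$. Both $m$ and $\gamma$ are monotone under inclusion.

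\begin{claim}\label{cl:split}
$\gamma(X)m(X)\ge\eps^2(|X|/w)^{1/14}$ whenever $|X|\ge w$.
\end{claim}

We use induction on $|X|$, and may assume that $|X|>\eps^{-14}w$. By complementing the graph if necessary, we may assume that at least half of the weight counted by $m(X)$ is on vertices with at most $|X|/2$ neighbours in $X$. Apply Lemma~\ref{lem:comb} to the neighbourhoods in $X$ of these vertices.

In its first case, $|Y|\ge|X|/4\ge w$ and $m(Y)\le m(X)/2$. So $Y\ne X$ and $\gamma(X)m(X)\ge2\gamma(Y)m(Y)$, and the claim follows by induction.

In its second case, the private parts of the $k$ neighbourhoods form a blockade $(C_1,\ldots,C_k)$ that is split by $W$, of width at least $\max(s/2,|X|/k^{14})$. If $k\ge1/\eps$, then $|X|/k^{14}\ge|A|/k^{56}$ and the second outcome holds. So $k<1/\eps$, and each $|C_j|>w$. Concatenating split blockades inside $C_1,\ldots,C_k$ gives a split blockade. Therefore
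\[\gamma(X)m(X)\ge\sum_{j=1}^k\gamma(C_j)m(C_j)\ge k\eps^2\Bigl(\frac{|X|}{k^{14}w}\Bigr)^{1/14}.\]
This proves Claim~\ref{cl:split}.

Taking $X=A$ gives $\gamma(A)\ge1/\eps$. So the second outcome holds after all, a contradiction. This proves Lemma~\ref{lem:split}.
\end{proof}

\begin{lemma}\label{lem:pass}
Let $(B_1,\ldots,B_K)$ be a blockade with $K\ge2$, and let $x\in(0,1)$. Then either
\begin{itemize}
\item there are $B_j'\subseteq B_j$ with $|B_j'|\ge|B_j|/K^{128}$ for all $j$, such that no vertex of $B_j'$ is $x$-mixed on $B'_{\ell}$ when $j<\ell$; or
\item for some $j$ there is a blockade in $B_j$, split by $B_1\cup\cdots\cup B_{j-1}$, of length $k\ge K$ and width at least $\max(x/K^{128},k^{-57})|B_j|$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\eps:=K^{-3}$. For $j=K,K-1,\ldots,2$ in turn, apply Lemma~\ref{lem:split} with $A$ the current $j$th block and $W$ the union of the current earlier blocks. Each earlier block receives weight $1/(j-1)$, spread evenly over its vertices. If the first outcome occurs, replace the $j$th block by $X$, and delete from the earlier blocks all vertices that are $x$-mixed on $X$.

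Each step deletes at most a fraction $K\eps=K^{-2}$ of each earlier block. So every block has at least half of its original size when its turn comes, and it does not change after its turn. If the second outcome of Lemma~\ref{lem:split} ever occurs, we obtain the second outcome here, and otherwise we obtain the first. This proves Lemma~\ref{lem:pass}.
\end{proof}

\begin{lemma}\label{lem:purify}
Let $a:=400$, $i<h$ and $x\in(0,1)$. Let $(B_1,\ldots,B_K)$ be an $i$-blind blockade of width at least $w$, with $K\ge2$. Then there is either
\begin{itemize}
\item an $x$-pure blockade $(B_1',\ldots,B_K')$ of width at least $w/K^a$, with each $B_j'\subseteq B_j$; or
\item an $(i+1)$-blind blockade of length $k\ge K$ and width at least $\max(x/K,1/k)^aw$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $x':=x/(4K^{128})$. Apply Lemma~\ref{lem:pass} with $x'$, and then apply it with $x'$ to the resulting blockade, taken in reverse order. Suppose that either application gives a split blockade. It is $(i+1)$-blind by Lemma~\ref{lem:descent}, and its width is at least
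\[\max(x'/K^{128},k^{-57})\,w/K^{128}\ge\max(x/K,1/k)^aw.\]

Otherwise we obtain blocks of size at least $w/K^{256}$, such that no vertex in one of them is $(x/4)$-mixed on another. Let $B,B'$ be two of these blocks, with density $\rho$ between them. Choose $u,u'\in B$ and $v,v'\in B'$ independently and uniformly. The pairs $uv,uv'$ differ in adjacency with probability at most $x/2$, and so do $uv',u'v'$. Hence $uv,u'v'$ differ with probability at most $x$, and so $\min(\rho,1-\rho)\le2\rho(1-\rho)\le x$. This proves Lemma~\ref{lem:purify}.
\end{proof}

\section{Using a pure blockade}\label{sec:pure}

In this section and the next, we assume that $H$ has a vertex $v$ such that $H\setminus v$ has the \erh{} property, with exponent $\tau\le1$. We put $L:=1+3/\tau$.

\begin{lemma}\label{lem:pattern}
Let $0<x\le y\le c$. Let $(B_1,\ldots,B_K)$ be an $x^3$-pure blockade of width at least $w$ in an $H$-free graph $G$, with $K\ge y^{-L}$. Let $Z\subseteq V(G)$ be disjoint from its blocks. Then either
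\begin{itemize}
\item $G$ has a $y^2$-restricted set of size at least $w$; or
\item for some $j$, at most $y|Z|$ vertices of $Z$ are $x$-mixed on $B_j$.
\end{itemize}
\end{lemma}
\begin{proof}
If the second outcome fails, then by counting, some $z\in Z$ is $x$-mixed on at least $yK$ blocks. Let $J$ be the graph whose vertices are these blocks, two being adjacent when the density between them is at least $1-x^3$.

Suppose that $J$ contains a copy of $H\setminus v$. From the block representing each vertex $u$ of $H\setminus v$, choose at random a neighbour of $z$ if $uv\in E(H)$, and a nonneighbour of $z$ otherwise. Each choice is made from at least a fraction $x$ of the block. So two chosen vertices disagree with $J$ in adjacency with probability at most $x^3/x^2=x$. Since $h^2x<1$, some choice has no disagreement, and together with $z$ it forms a copy of $H$, which is impossible.

Thus $J$ has a clique or stable set of size at least $(yK)^\tau\ge y^{-3}\ge8/y^2$. As $x^3\le y^2/8$, Lemma~\ref{lem:restr} gives the first outcome. This proves Lemma~\ref{lem:pattern}.
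\end{proof}

\section{Iterative sparsification}\label{sec:iter}

\begin{lemma}\label{lem:step}
Suppose that $H$ is $i$-divisive, where $i<h$. Then there is $b\ge1$ with the following property. Let $0<x\le y\le c$, and let $G$ be $H$-free, with $V(G)$ $y$-restricted and $|G|\ge1/y$. Then $G$ has either
\begin{itemize}
\item a $y^2$-restricted set of size at least $y^b|G|$; or
\item an $(i+1)$-blind blockade of length $k\ge1/y$ and width at least $\max(x,1/k)^b|G|$; or
\item an $x$-homogeneous blockade of length at least $y^{-1/2}$ and width at least $y^b|G|$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $D$ and $a$ be as in Lemmas~\ref{lem:long} and~\ref{lem:purify}, and put $b:=a(L+4)+LD+1$. Suppose that the first two outcomes fail. We assume that $G$ has maximum degree at most $y|G|$; the argument when $\overline G$ does is the same, with neighbours and nonneighbours exchanged.

\begin{claim}\label{cl:step}
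Every $S\subseteq V(G)$ with $|S|\ge|G|/2$ has disjoint subsets $X,Y$ with $|X|\ge y^b|G|$ and $|Y|\ge|S|-5y|G|$, such that each vertex of $Y$ has fewer than $x|X|$ neighbours in $X$.
\end{claim}

Choose $T\subseteq S$ of size $\lceil y|G|\rceil\le2y|G|$, and apply Lemma~\ref{lem:long} to $G[T]$ with $\eps=y^L$. Since our first outcome fails, $T$ contains an $i$-blind blockade of length $K:=\lceil y^{-L}\rceil\le y^{-L-1}$ and width at least $w:=y^{LD+1}|G|$. Apply Lemma~\ref{lem:purify} to it, with $x^3$ in place of $x$.

If this gives an $(i+1)$-blind blockade of length $k\ge K$, then $y\ge\max(x,1/k)$ and $x^3/K\ge x^{L+4}$. So its width is at least $\max(x,1/k)^b|G|$, contrary to our assumption. Hence $T$ contains an $x^3$-pure blockade of length $K$ and width at least $w/K^a\ge y^b|G|$.

By Lemma~\ref{lem:pattern} with $Z=S\setminus T$, there is a block $X$ on which at most $y|G|$ vertices of $S\setminus T$ are $x$-mixed. The degree bound shows that at most $2y|G|$ vertices have more than $|X|/2$ neighbours in $X$. Deleting both kinds of vertex from $S\setminus T$ leaves a suitable set $Y$. This proves Claim~\ref{cl:step}.

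Apply the claim to $V(G)$, then to the resulting set $Y$, and so on, $\lceil y^{-1/2}\rceil$ times in all. This is possible because $5y\cdot y^{-1/2}\le1/2$. The sets $X$ obtained form a blockade as in the third outcome. This proves Lemma~\ref{lem:step}.
\end{proof}

\begin{theorem}\label{thm:round}
If $i<h$ and $H$ is $i$-divisive, then $H$ is $(i+1)$-divisive.
\end{theorem}
\begin{proof}
Take $b$ from Lemma~\ref{lem:step}. By Theorem~\ref{thm:rodl}, there is $t\ge b$ such that every $H$-free graph $G$ has a $c$-restricted set of size at least $c^t|G|$. We show that $d:=6t+2$ works.

Let $x\in(0,c]$, and let $G$ be $H$-free with $|G|\ge x^{-d}$. Say that $y$ is \emph{attained} if $G$ has a $y$-restricted set of size at least $y^t|G|$. Let $y$ be the first term of $c,c^2,c^4,\ldots$ such that either $y<x^3$ or $y^2$ is not attained. Then $y\ge x^6$, and $y$ is attained, by a set $S$ say.

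Suppose first that $y\ge x^3$. Then $|S|\ge x^{3t-d}\ge1/y$, so Lemma~\ref{lem:step} applies to $G[S]$, with $x^3$ in place of $x$. Its first outcome would show that $y^2$ is attained, since $t\ge b$. So we get an $(i+1)$-blind or $x$-homogeneous blockade, of some length $k\ge y^{-1/2}$. Both $y$ and $\max(x^3,1/k)$ are at least $\max(x,1/k)^3$. Hence the width is at least $\max(x,1/k)^{3b+3t}|G|$, as required.

Now suppose that $y<x^3$. Then $x^2|S|\ge x^d|G|\ge1$, so $S$ includes $\lceil1/x\rceil$ disjoint sets of size $\lceil x^2|S|\rceil$. Since $S$ is $x^3$-restricted, they form an $x$-homogeneous blockade, and its width is at least $x^d|G|$. This proves Theorem~\ref{thm:round}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
We use induction on $h$; the case $h\le2$ is trivial. Since $H\setminus v_1$ is a chain, the assumption of Section~\ref{sec:pure} holds with $v=v_1$. Now $H$ is $1$-divisive, and so $h$-divisive by Theorem~\ref{thm:round}. No blockade of length at least two is $h$-blind. So by Lemma~\ref{lem:long}, there is $D$ such that for all $\eps\in(0,\frac12]$, every $H$-free graph $G$ has an $\eps$-restricted set of size at least $\eps^D|G|$.

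Let $G$ be $H$-free with $|G|\ge2$, and let $q\ge2$ be the size of its largest clique or stable set. Put $\eps:=|G|^{-1/(D+1)}$. If $\eps\le1/2$, there is an $\eps$-restricted set $S$ with $|S|\ge1/\eps$, and a greedy choice in $S$ gives $q\ge|S|/(\eps|S|+1)\ge1/(2\eps)$. The bound $q\ge1/(2\eps)$ is trivial if $\eps>1/2$. Thus $q^2\ge2q\ge|G|^{1/(D+1)}$. This proves Theorem~\ref{thm:chain}.
\end{proof}

\section{Monotone paths}

In this section graphs are ordered, $H=M_h$ with $h\ge3$, and isomorphisms respect the order. We assume inductively that $M_{h-1}$ has the \erh{} property, with exponent $\tau\le1$.

A blockade is \emph{increasing} if all vertices of each block precede all vertices of the next. We now call a blockade \emph{$i$-blind} if it is increasing, and each of its vertices is $i$-blind on every \emph{later} block. An increasing blockade is \emph{forward $x$-pure} if none of its vertices is $x$-mixed on a later block.

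Suppose that $(B_1,\ldots,B_K)$ is forward $x$-pure, with $x<1/2$. For $u\in B_j$ and $\ell>j$, put $t(u,\ell):=1$ if $u$ is adjacent to most of $B_\ell$, and $t(u,\ell):=0$ otherwise. The vertices of $B_\ell$ whose adjacency to $u$ is the minority one are the \emph{exceptions} for $u$; there are fewer than $x|B_\ell|$ of them.

Since blindness now goes in only one direction, we can make only one of the two passes in Lemma~\ref{lem:purify}.

\begin{lemma}\label{lem:forward}
Let $i<h$ and $x\in(0,1)$. Let $(B_1,\ldots,B_K)$ be an $i$-blind blockade of width at least $w$, with $K\ge2$. Then there is either
\begin{itemize}
\item a forward $x$-pure blockade $(B_1',\ldots,B_K')$ of width at least $w/K^{128}$, with each $B_j'\subseteq B_j$; or
\item an $(i+1)$-blind blockade, inside one of the blocks, of length $k\ge K$ and width at least $\max(x^2/K^{256},k^{-58})w$.
\end{itemize}
\end{lemma}
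\begin{proof}
Apply Lemma~\ref{lem:pass}. We may assume that it gives a split blockade in some $B_j$, of length $k\ge K$ and width $w'\ge\max(x/K^{128},k^{-57})|B_j|$. Since $kw'\le|B_j|$, we have $k\le K^{128}/x$.

Put $m:=\lceil w'/k\rceil$, and scan $B_j$ in order. As soon as some unused block has $m$ vertices after the last vertex selected, select these vertices and declare that block used. Each step passes over at most $m-1$ vertices of any other unused block, and $k(m-1)<w'$, so all $k$ blocks are eventually used. The selected sets form an increasing blockade of width at least $w'/k$, split by $B_1\cup\cdots\cup B_{j-1}$.

Let $C,C'$ be two selected sets, with $C$ before $C'$. Some $z\in B_1\cup\cdots\cup B_{j-1}$ is complete to $C$ and anticomplete to $C'$. It would extend any monotone induced path that starts in $C$ and continues in $C'$. Since $z$ is $i$-blind on $B_j$, the new blockade is $(i+1)$-blind. This proves Lemma~\ref{lem:forward}.
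\end{proof}

To replace the second pass, we use the other end of the path.

\begin{lemma}\label{lem:back}
There is $e\ge1$ with the following property. Let $\eps\in(0,\frac12]$, let $A$ be a set of vertices in an $M_h$-free ordered graph, and let $Z$ be a set of at most $1/\eps$ vertices that all come after $A$. Then there is $X\subseteq A$ with $|X|\ge\eps^e|A|$ such that either
\begin{itemize}
\item $X$ is $\eps$-restricted; or
\item each vertex of $Z$ is complete or anticomplete to $X$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\lambda:=1+5/\tau$, $K:=\lceil\eps^{-\lambda}\rceil$, $x:=K^{-7}$ and $e:=(\lambda+1)(270h+5)$. Thus $\eps^{-6}\le K\le\eps^{-\lambda-1}$. If $|A|<K$, we may take $|X|\le1$. Otherwise divide $A$ into $K$ intervals of size at least $|A|/(2K)$. These form a $1$-blind blockade.

Apply Lemma~\ref{lem:forward} repeatedly, keeping only $K$ blocks each time its second outcome occurs. Each application multiplies the width by at least $K^{-270}$, and we cannot reach an $h$-blind blockade. So $A$ contains a forward $x$-pure blockade $(B_1,\ldots,B_K)$ of width at least $K^{-270h}|A|$.

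If no vertex of $Z$ is $(\eps/2)$-mixed on some block $B_j$, then deleting at most half of $B_j$ gives the second outcome. So we may assume that some $z\in Z$ is $(\eps/2)$-mixed on $B_j$ for all $j$ in a set $I$ of size at least $\eps K$.

For each $j\in I$, let $N_j$ be the set of nonneighbours of $z$ in $B_j$. Choose $b_j\in N_j$ and $b_j'\in B_j\setminus N_j$, independently and uniformly. Let $J$ be the ordered graph on $I$ in which $j<\ell$ are adjacent if $t(b_j,\ell)=1$. With probability at least $1-2K^2x/\eps\ge1/2$, neither $b_\ell$ nor $b'_\ell$ is an exception for $b_j$, for any $j<\ell$ in $I$. In that event $J$ is $M_{h-1}$-free, since a copy $j_1<\cdots<j_{h-1}$ would give a copy $b_{j_1},\ldots,b_{j_{h-2}},b'_{j_{h-1}},z$ of $M_h$. As $|I|^\tau\ge\eps^{-5}$, the graph $J$ then has a clique or stable set of size $m:=\lceil\eps^{-5}\rceil$.

Consequently there are a fixed $m$-element set $R\subseteq I$ and a fixed $\sigma\in\{0,1\}$ such that, with probability at least $K^{-m}/4\ge K^{-2m}$, we have $t(b_j,\ell)=\sigma$ for all $j<\ell$ in $R$. For $j\in R$, let $C_j$ be the set of $u\in N_j$ with $t(u,\ell)=\sigma$ for all $\ell\in R$ with $\ell>j$. By independence, $\prod_{j\in R}|C_j|/|N_j|\ge K^{-2m}$. So at least $m/2\ge8/\eps$ indices $j\in R$ satisfy
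\[|C_j|\ge K^{-4}|N_j|\ge K^{-5}|B_j|.\]
These sets $C_j$ form an $xK^5$-homogeneous blockade, and $xK^5=K^{-2}\le\eps/8$. Lemma~\ref{lem:restr}, applied inside $A$, gives the first outcome. This proves Lemma~\ref{lem:back}.
\end{proof}

\begin{lemma}\label{lem:opurify}
Let $a:=2e+258$. In $M_h$-free ordered graphs, Lemma~\ref{lem:purify} holds with this value of $a$ and with one more possible outcome: there is a $K^{-1}$-restricted set of size at least $w/K^a$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:forward} with $\xi:=x/(2K^e)$ in place of $x$. Its second outcome gives the required $(i+1)$-blind blockade. So assume that it gives a forward $\xi$-pure blockade $(B_1',\ldots,B_K')$.

Fix $j<K$, and choose $z_\ell\in B'_\ell$ at random for each $\ell>j$. Since $K\xi\le1/2$, there is a choice for which the set $A$ of vertices in $B_j'$ that have no $z_\ell$ as an exception has size at least $|B_j'|/2$. Apply Lemma~\ref{lem:back} to $A$ and $Z=\{z_{j+1},\ldots,z_K\}$, with $\eps=1/K$. Unless the extra outcome holds, we get $X_j\subseteq A$ with $|X_j|\ge|B_j'|/(2K^e)$, to which each $z_\ell$ is complete or anticomplete. Hence, for each $\ell>j$, the value $t(u,\ell)$ is the same for all $u\in X_j$.

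Do this for each $j<K$, and put $X_K:=B_K'$. For $j<\ell$, each vertex of $X_j$ has fewer than $\xi|B_\ell'|\le x|X_\ell|$ exceptions in $X_\ell$. So $(X_1,\ldots,X_K)$ is $x$-pure, and its width is at least $w/K^a$. This proves Lemma~\ref{lem:opurify}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
The case $h\le2$ is trivial. For $h\ge3$, define $i$-divisive as before, using the present meaning of $i$-blind. We repeat the proof of Theorem~\ref{thm:chain}, with the following changes.
\begin{itemize}
\item To see that $M_h$ is $1$-divisive, take the first and second halves of the order.
\item The proof of Lemma~\ref{lem:long} is unchanged, since placing $i$-blind blockades inside the blocks of an $i$-blind blockade again gives an increasing, $i$-blind blockade.
\item In Lemma~\ref{lem:pattern}, let $v$ be the last vertex of $M_h$. Require the blockade to be increasing and $Z$ to come after all its blocks, and order $J$ by the order of the blocks. The copy of $H$ found in the proof then respects the order.
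\item In Claim~\ref{cl:step}, let $T$ be an initial segment of $S$, so that these requirements are met. Use Lemma~\ref{lem:opurify} in place of Lemma~\ref{lem:purify}. Its extra outcome gives the first outcome of Lemma~\ref{lem:step}, because $K^{-1}\le y^2$ and $w/K^a\ge y^b|G|$.
\item Theorem~\ref{thm:rodl} holds for ordered graphs. Indeed, R\"odl and Winkler~\cite{rw} showed that for each ordered graph $H$ there is an unordered graph $H'$, every ordering of which contains $H$; so $H$-free ordered graphs are $H'$-free.
\end{itemize}
This proves Theorem~\ref{thm:mono}.
\end{proof}

\section{Corollaries}\label{sec:cor}

We return to unordered graphs. A graph $H$ is \emph{viral} if there is $d>0$ such that for all $\eps\in(0,\frac12)$, every graph $G$ with at most $(\eps^d|G|)^{|H|}$ copies of $H$ has an $\eps$-restricted set of size at least $\eps^d|G|$. We need two known results:
\begin{itemize}
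\item a graph is viral if and only if it has the \erh{} property (Buci\'c, Fox and Pham~\cite{bfp}); and
\item if $H$ has a leaf $u$ and a co-leaf $v$ such that $H\setminus u$ and $H\setminus v$ are viral, then $H$ is viral (the one-graph case of~\cite[Theorem 7.8]{nss4}).
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The hypothesis passes to induced subgraphs. So by induction we may assume that $|H|\ge3$, and that all proper induced subgraphs of $H$ have the \erh{} property. If $H$ is not prime, apply Theorem~\ref{thm:aps}. If $H$ is a chain, apply Theorem~\ref{thm:chain}. Otherwise $H$ has a leaf and a co-leaf, and the two results above apply. This proves Theorem~\ref{thm:class}.
\end{proof}

It follows that all the graphs of Theorem~\ref{thm:class} are viral. They include all chains, because every prime induced subgraph of a chain is a chain. To see this, note that in the inherited list, each vertex is complete or anticomplete to the later vertices other than the next one. If some vertex with at least two later vertices were complete or anticomplete to all of them, then those later vertices would have the same neighbours among the remaining vertices, contrary to primeness.

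Finally, we indicate where the method stops. Lemma~\ref{lem:descent} works because deleting $v_i$ separates a \emph{single} vertex from the rest of $H_{i+1}$. If $v_i$ has at least two later neighbours and at least two later nonneighbours, the resulting condition concerns several vertices on each side, and we have no analogue of Lemma~\ref{lem:split} for it. Thus we do not recover the results for the five-cycle~\cite{c5} or the graph of~\cite{tn}, and the following remains open as far as we know.

\begin{conjecture}
If every prime induced subgraph of $H$ with at least three vertices has a leaf, then $H$ has the \erh{} property. In particular, every forest has it.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{aps}
N.~Alon, J.~Pach and J.~Solymosi.
Ramsey-type theorems with forbidden subgraphs.
\emph{Combinatorica}, 21:155--170, 2001.

\bibitem{bfp}
M.~Buci\'c, J.~Fox and H.~T.~Pham.
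Equivalence between Erd\H{o}s--Hajnal and polynomial R\"odl and Nikiforov conjectures.
arXiv:2403.08303, 2024.

\bibitem{ckos}
M.~Chudnovsky, R.~Kim, S.~Oum and P.~Seymour.
Unavoidable induced subgraphs in large graphs with no homogeneous sets.
\emph{J. Combin. Theory Ser. B}, 118:1--12, 2016.

\bibitem{bull}
M.~Chudnovsky and S.~Safra.
The Erd\H{o}s--Hajnal conjecture for bull-free graphs.
\emph{J. Combin. Theory Ser. B}, 98:1301--1310, 2008.

\bibitem{c5}
M.~Chudnovsky, A.~Scott, P.~Seymour and S.~Spirkl.
Erd\H{o}s--Hajnal for graphs with no 5-hole.
\emph{Proc. Lond. Math. Soc.} (3), 126:997--1014, 2023.

\bibitem{eh}
P.~Erd\H{o}s and A.~Hajnal.
Ramsey-type theorems.
\emph{Discrete Appl. Math.}, 25:37--52, 1989.

\bibitem{hjz}
S.~Huang, Y.~Ju and Y.~Zhou.
Erd\H{o}s--Hajnal conjecture beyond five-vertex graphs.
arXiv:2606.06258, 2026.

\bibitem{hzz}
S.~Huang, Yidong Zhou and Yuwen Zhou.
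The Erd\H{o}s--Hajnal property for paths.
arXiv:2611.01963, 2026.

\bibitem{ng}
T.~H.~Nguyen.
Erd\H{o}s--Hajnal for excluding paths.
arXiv:2610.24887, 2026.

\bibitem{nss4}
T.~Nguyen, A.~Scott and P.~Seymour.
Induced subgraph density. IV. New graphs with the Erd\H{o}s--Hajnal property.
arXiv:2307.06455, 2023.

\bibitem{nss6}
T.~Nguyen, A.~Scott and P.~Seymour.
Induced subgraph density. VI. Bounded VC-dimension.
\emph{Adv. Math.}, 482:110601, 2025.

\bibitem{nss7}
T.~Nguyen, A.~Scott and P.~Seymour.
Induced subgraph density. VII. The five-vertex path.
\emph{Proc. Lond. Math. Soc.} (3), 132:e70133, 2026.

\bibitem{pt}
J.~Pach and I.~Tomon.
Erd\H{o}s--Hajnal-type results for monotone paths.
\emph{J. Combin. Theory Ser. B}, 151:21--37, 2021.

\bibitem{rodl}
V.~R\"odl.
On universality of graphs with uniformly distributed edges.
\emph{Discrete Math.}, 59:125--134, 1986.

\bibitem{rw}
V.~R\"odl and P.~Winkler.
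A Ramsey-type theorem for orderings of a graph.
\emph{SIAM J. Discrete Math.}, 2:402--406, 1989.

\bibitem{tn}
V.-H.~Tran and T.~M.~Nguyen.
The Erd\H{o}s--Hajnal property for the six-vertex graph with edge set $\{ab,bc,cd,de,af,bf,df\}$.
arXiv:2608.28551, 2026.

\end{thebibliography}
\end{document}
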